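\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\HN}{\mathcal H_N}
\newcommand{\KN}{\mathcal K_N}
\newcommand{\br}{\bar\rho}
\newcommand{\nn}{\mathsf n}
\DeclareMathOperator{\dv}{div}

\title[Optimal rates in the mean field limit]
{Optimal Rates in the Mean Field Limit\\ for Repulsive Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ Brownian particles on the torus, at fixed viscosity, with an even integrable
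interaction potential $V\ge1$ such that $|x||\nabla V|\le AV$. Nothing is assumed on the Fourier
transform of $V$. We prove the modulated free energy estimate of Bresch, Jabin and Wang with the
explicit error $\eps_N=\int\min(V,V^2/N)$. For Riesz potentials $\eps_N$ is of order $1/N$,
$\log N/N$ or $N^{1-d/s}$ according as $s<d/2$, $s=d/2$ or $d/2<s<d$, and we show that this entropy
rate is optimal in each case. When $V\in L^p$ with $p>1$, we also prove that the marginals converge
at the rate $\eps_N$, and not merely $\sqrt{\eps_N}$. This holds in Wasserstein distance, in $L^1$ if
$p>2$, and in $L^1$ up to a factor $\log N$ otherwise. In particular the marginals of the Coulomb
gas in dimensions two and three converge in $L^1$ at the optimal rate $1/N$, at any temperature and
for as long as the limit is smooth.
\end{abstract}

\maketitle

\section{Introduction}

We study $N$ particles on the torus $\Pi^d=\R^d/\mathbb Z^d$ which interact through an even
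potential $V$ and are driven by independent Brownian motions,
\begin{equation}\label{sde}
dX_i=-\frac1N\sum_{j\ne i}\nabla V(X_i-X_j)\,dt+\sqrt{2\sigma}\,dB_i .
\end{equation}
The viscosity $\sigma>0$ is fixed. After rescaling time and dividing $V$ by $\sigma$ we take
$\sigma=1$. No smallness will be required of $V$, so every temperature is covered. The joint law
$\rho_N$ solves
\begin{equation}\label{liouville}
\partial_t\rho_N=\sum_i\dv_i\bigl(\nabla_i\rho_N+\rho_N\nabla_iU\bigr),\qquad
U=\frac1N\sum_{i<j}V(x_i-x_j),
\end{equation}
and it is compared with $\br_N=\br^{\otimes N}$, where
\begin{equation}\label{mf}
\partial_t\br=\dv(\br\,\nabla\psi),\qquad \psi=\log\br+V\star\br .
\end{equation}
Our aim is to find the true size of the relative entropy
$\HN=\frac1N\int\rho_N\log(\rho_N/\br_N)$, and of the distance between the marginal $\rho_{N,k}$ of
rank $k$ and $\br^{\otimes k}$.

Bresch, Jabin and Wang \cite[Theorem 3.2]{BJW1} combined the relative entropy of \cite{JW} with the
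modulated energy of \cite{Se}. They bounded both quantities by $CN^{-\theta}$, with an unspecified
$\theta>0$, for a class of repulsive potentials. Their hypotheses include $\hat V\ge0$, a bound on
$\nabla_\xi\hat V$ and several pointwise conditions. Later work on the exponent has concentrated on
Riesz potentials, $V\sim|x|^{-s}$ with $0<s<d$, and on the logarithm, labelled $s=0$. For $s>0$,
sharp commutator estimates give the error $N^{s/d-1}$, which is optimal at zero temperature; see
\cite{CRS,HRS}. At positive temperature, $\HN\le C/N$ was obtained for $s=0$ by Delgadino and Gvalani
\cite{DG}, and for $s<d/2$ by Wang and Zhao \cite{WZ} and by Delgadino, Gvalani and Rosenzweig
\cite{DGR}. For $s\ge d/2$, Duerinckx and Jabin \cite[Theorem 2.1]{DJ2} bounded the logarithm of the
equilibrium partition function by $C\log N$ or $CN^{2-d/s}$, at high temperature and for a uniform
background. They expected these orders to be sharp. We know of no corresponding result for the
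dynamics.

The usual passage from $\HN$ to the marginals, through Pinsker's inequality, loses a square root.
Lacker \cite{La} showed that the marginals converge at the rate $k/N$ for bounded or Lipschitz
forces, and S.~Wang \cite{Wa} reached certain $W^{-1,\infty}$ forces such as the Biot--Savart kernel.
Duerinckx and Jabin \cite{DJ1} obtained the rate $1/N$ for square integrable forces and short times.
These results do not cover the Coulomb gradient flow in any dimension $d\ge2$. Sharp bounds on the
size of chaos for log and Riesz gas measures with $s<d/2$ are announced in \cite{DGR}, in a companion
work that we have not seen.

This paper contains three results. The first keeps only two of the hypotheses of \cite{BJW1} and
replaces $N^{-\theta}$ by an explicit error $\eps_N$. For $d/2<s<d$ this error is $N^{1-d/s}$, which
is smaller than $N^{s/d-1}$. The second shows that the marginals converge at the rate $\eps_N$
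itself, with a logarithmic loss in $L^1$ for the more singular potentials. The third gives lower
bounds for independent initial data.

Section 2 computes the evolution of the modulated free energy, and Section 3 states the results.
Section 4 proves a lemma on nonnegative kernels, which takes the place of all Fourier arguments.
Sections 5 and 6 apply it to the joint law and to the first marginal, and Section 7 completes the
upper bounds. The lower bounds are proved in Section 8. Section 9 lists what remains open.

\section{The modulated free energy and its evolution}

For a symmetric kernel $W(x,y)$, let
\begin{equation}\label{defF}
\widetilde W(x,y)=\iint W\,d(\delta_x-\br)\,d(\delta_y-\br),\qquad
F[W]=\frac1N\sum_{i<j}\widetilde W(x_i,x_j).
\end{equation}
An even function $W$ is identified with the kernel $W(x-y)$. The map $F$ is linear and vanishes on
constants. For a probability density $\nu$ on $\Pi^{dN}$ we set
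\[
H(\nu)=\int\nu\log\frac\nu{\br_N},\qquad E^W(\nu)=H(\nu)+\int F[W]\,d\nu .
\]
Then $\HN=H(\rho_N)/N$. The quantity $\KN=\frac1N\int F[V]\,d\rho_N$ is, up to $O(1/N)$, the
modulated potential energy of \cite{BJW1}, and $\HN+\KN$ is the modulated free energy. Following
\cite{BJW1,BJW2}, we shall keep only a short range part $W$ of $V$ in this functional. We also allow
an additional drift $\beta$, which will be used to condition on rare events.

In the rest of this section $V$ is smooth, and $\br>0$ solves $\partial_t\br=\dv(\br\nabla\psi)$ for
some smooth $\psi$. We measure the defect in the second equation of \eqref{mf} by
$e=\log\br+\frac{N-1}NV\star\br-\psi$. Define
\[
v_i=\nabla_i\log\nu+\nabla_iU-\nabla\psi(x_i),\qquad \D(\nu)=\int\sum_i|v_i|^2\,d\nu,
\]
\[
K^W_\varphi(x,y)=\nabla W(x-y)\cdot\bigl(\nabla\varphi(x)-\nabla\varphi(y)\bigr),\qquad
K_\varphi=K^V_\varphi .
\]
With this notation \eqref{liouville} is the case $\beta=0$ of
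\begin{equation}\label{drift}
\partial_t\nu=\sum_i\dv_i\bigl(\nu\,(\nabla\psi(x_i)+v_i-\beta_i)\bigr).
\end{equation}

\begin{Lemma}\label{evol}
Let $W$ be smooth and even, and let $\nu$ be a smooth positive solution of \eqref{drift}. With
$b_i=\nabla_iF[V-W]+\nabla e(x_i)$,
\begin{equation}\label{ineq}
\frac d{dt}E^W(\nu)+\frac12\D(\nu)\le\frac12\int\bigl(|b|^2+|\beta|^2\bigr)d\nu-\int F[K^W_\psi]\,d\nu .
\end{equation}
\end{Lemma}

\begin{proof}
Let $L=\log(\nu/\br_N)+F[W]$. Since
$\nabla_iF[V]=\nabla_iU-\frac{N-1}N\nabla V\star\br(x_i)$, we have $\nabla_iL=v_i-b_i$. Write
$D_t=\partial_t-\sum_i\nabla\psi(x_i)\cdot\nabla_i$. Then
\[
\frac d{dt}\int L\,d\nu=\int D_tL\,d\nu-\int(v-\beta)\cdot(v-b)\,d\nu .
\]
Both $\int D_t\log\nu\,d\nu$ and $\int D_t\log\br_N\,d\nu$ equal $\int\sum_i\Delta\psi(x_i)\,d\nu$, so
they cancel. Along the flow of $-\nabla\psi$, the measures $\delta_{x_i}-\br$ are transported by
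$-\nabla\psi$. Hence \eqref{defF} gives $D_tF[W]=-F[K^W_\psi]$. Finally,
$-(v-\beta)\cdot(v-b)\le\frac12(-|v|^2+|b|^2+|\beta|^2)$.
\end{proof}

To apply Gronwall's lemma we need, up to errors of order $N\eps_N$:

\smallskip\noindent
I) \emph{A bound from below}, $E^W\ge\frac12H$.

\noindent
II) \emph{A bound from above} for the right-hand side of \eqref{ineq} in terms of $E^W$.

\smallskip\noindent
Both will follow from Lemma \ref{key}.

\section{Assumptions and main results}

\noindent{\bf I) The setting.} We assume that $V$ is bounded below. Adding a constant, which does not
change the dynamics, we take $V\ge1$. Our hypotheses are
\begin{gather}
V(-x)=V(x),\qquad V\ge1,\qquad V\in L^p(\Pi^d)\ \text{ for some }1\le p<\infty,\label{h1}\\
V\in C^1(\Pi^d\setminus\{0\}),\qquad |x|\,|\nabla V(x)|\le A\,V(x).\label{h2}
\end{gather}
They correspond to (3.1) and (3.4) in \cite{BJW1}, where $p>1$. They allow Fourier coefficients of
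both signs, anisotropic singularities, and oscillating ones such as $|x|^{-s}(2+\sin\log|x|)$. The
rate is
\begin{equation}\label{rate}
\eps_N=\int_{\Pi^d}\min\Bigl(V,\frac{V^2}N\Bigr)dx .
\end{equation}
It tends to $0$ and satisfies $1\le N\eps_N\le CN^{(2-p)_+}$. By a \emph{Riesz potential} we mean
$\hat V(k)=a|k|^{s-d}$ for $k\ne0$, with $a>0$ and $0\le s<d$. It satisfies \eqref{h1}--\eqref{h2},
and
\[
\eps_N\asymp\frac1N\quad(s<d/2),\qquad \eps_N\asymp\frac{\log N}N\quad(s=d/2),\qquad
\eps_N\asymp N^{1-d/s}\quad(s>d/2).
\]

Throughout, $N\ge2$ and $\br$ is a smooth positive solution of \eqref{mf} on $[0,T]\times\Pi^d$ with
mass one. Solutions of \eqref{liouville} are defined by regularization. Call a sequence of smooth
potentials $V^n$ \emph{admissible} if it satisfies \eqref{h1}--\eqref{h2} with a common $A$, and
converges to $V$ in $C^1_{\rm loc}(\Pi^d\setminus\{0\})$ and in every $L^q$, $q<\infty$, containing
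$V$. Such sequences exist. Indeed, the values of $V$ on $\{1/n\le|x|\le2/n\}$ are comparable by
\eqref{h2} and evenness. One may therefore replace $V$ by one of these values on $\{|x|\le1/n\}$,
interpolate with a cutoff, and mollify at a much smaller scale.

Given a bounded initial density, a \emph{solution} $\rho_N$ is any weak limit, for all $t$, of the
classical solutions $\rho^n_N$ associated with an admissible sequence. Limit points exist, since the
dissipation of $\int(\log\rho_N^n+U^n)\,d\rho^n_N$ makes these curves equicontinuous in Wasserstein
distance. If $V$ is smooth off the origin, one can take $V^n=V$ for $|x|\ge2/n$. The law of a
collision-free solution of \eqref{sde} is then a solution in this sense.

Constants may depend on $d,p,A,V,\br,T$, but never on $N$ or $k$.

\medskip
\noindent{\bf II) Upper bounds.}

\begin{Theorem}\label{T1}
Assume \eqref{h1}--\eqref{h2}. Every solution satisfies
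\[
\HN(t)+|\KN(t)|\le C\bigl(\HN(0)+|\KN(0)|+\eps_N\bigr),\qquad 0\le t\le T.
\]
In particular $\HN(t)\le C\eps_N$ if $\rho_N(0)=\br(0)^{\otimes N}$.
\end{Theorem}

Let $W_1$ be the Wasserstein distance on $\Pi^{dk}$ for the metric $\max_i|x_i-y_i|$.

\begin{Theorem}\label{T2}
Assume \eqref{h1}--\eqref{h2} with $p>1$, and $\rho_N(0)=\br(0)^{\otimes N}$. For $0\le t\le T$ and
$1\le k\le N$,
\begin{align}
W_1\bigl(\rho_{N,k},\br^{\otimes k}\bigr)&\le C\,k\log(2k)\,\eps_N,\label{m1}\\
\|\rho_{N,k}-\br^{\otimes k}\|_{L^1}&\le C\,k\,\eps_N\log N.\label{m2}
\end{align}
If $p>2$, then moreover
\begin{equation}\label{m3}
\|\rho_{N,k}-\br^{\otimes k}\|_{L^1}\le C\,\frac{k\log(2k)}N .
\end{equation}
\end{Theorem}

Estimate \eqref{m3} applies to all Riesz potentials with $s<d/2$, and hence to the Coulomb potential
for $d=2,3$.

\medskip
\noindent{\bf III) Lower bounds.}

\begin{Theorem}\label{T3}
Let $V$ be a Riesz potential and $\rho_N(0)=\br(0)^{\otimes N}$. In each case below, the inequalities
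hold for some $c>0$ and all large $N$.
\begin{enumerate}
\item[(i)] If $s\le d/2$ and $\br\equiv1$, then for each $t>0$,
$\HN(t)\ge c\,\eps_N$ and $W_1(\rho_{N,2}(t),1)\ge c/N$.
\item[(ii)] If $s>d/2$, then for each sufficiently small $t>0$, $\HN(t)\ge c\,\eps_N$.
\item[(iii)] If $s>d/2$, there is $\Lambda_0=\Lambda_0(d,s)$ such that, whenever
$\int\br(0)^2\ge\Lambda_0$ and $\br(T)\le2$,
\[
\sup_{t\le T}W_1\bigl(\rho_{N,1}(t),\br(t)\bigr)\ge c\,\eps_N .
\]
\end{enumerate}
\end{Theorem}

\begin{Remark}
Solutions as in (iii) exist. Fix $\br(0)$, and choose $T$ with $e^{T\Delta}\br(0)\le3/2$. For large
$m$, the map $\rho\mapsto\dv(\rho\,\nabla V\star\rho)$ sends $H^m$ to $H^{m-2+\min(1,d-s)}$. Hence for
small $a$, Duhamel's formula gives a smooth solution on $[0,T]$ close to the heat flow. See also
\cite{CRS} for global solutions and their relaxation when $s\ge d-2$.
\end{Remark}

\begin{Remark}
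Since $W_1$ is bounded by a multiple of the $L^1$ distance, the supremum of the exponents $\theta$ for
which the $L^1$ estimate of \cite{BJW1} holds is exactly $\min(1,d/s-1)$ for Riesz potentials of
order $s$. For the class \eqref{h1}--\eqref{h2} with $p>1$ it is $\min(1,p-1)$, as one sees by taking
$s$ slightly below $d/p$.
\end{Remark}

\section{A key lemma on nonnegative kernels}

In this section $(S,m)$ is a standard probability space, and $F$ and $H$ are defined with $m$ in place
of $\br$. We use repeatedly the entropy inequality
\begin{equation}\label{gibbs}
\int f\,d\mu\le\int\log\frac{d\mu}{dm}\,d\mu+\log\int e^f\,dm .
\end{equation}

\begin{Lemma}\label{key}
There is a universal constant $C_0\ge1$ with the following property. Let $W\ge0$ be a symmetric kernel
on $S^2$, and set
\[
\kappa=\sup_y\int W(x,y)\,m(dx),\qquad
\omega(W)=\sup_y\int\min\Bigl(W,\frac{W^2}N\Bigr)(x,y)\,m(dx).
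\]
If $\kappa\le1$, then every probability measure $\nu$ on $S^N$ with $H(\nu)<\infty$ satisfies
\begin{equation}\label{keyineq}
0\le\frac12\int\sum_i\Bigl(\frac1N\sum_{j\ne i}W(x_i,x_j)-6\Bigr)_+d\nu
\le\int F[W]\,d\nu+C_0\bigl(H(\nu)+N\omega(W)+\kappa^2\bigr).
\end{equation}
\end{Lemma}

The resulting lower bound on $\int F[W]\,d\nu$ is the dual form of a partition function estimate. It
is close to those of \cite{DJ2,WZ}, which rest on cluster expansions. We need the present form, valid
for any background and any integrable kernel, together with the middle term. The proof adds one
particle at a time; compare the martingale argument of \cite{LLN} for bounded kernels.

\begin{proof}
We have $W-2\kappa\le\widetilde W\le W+\kappa$ and $\sup_y\int|\widetilde W(x,y)|\,m(dx)\le4$. For
$0\le n<N$ let
\[
Y_n(x)=\frac1N\sum_{j\le n}\widetilde W(x,x_j).
\]
Then $Y_n\ge-2$, $\int Y_n\,dm=0$ and $F[W]=\sum_nY_n(x_{n+1})$. Write $\E$ for the expectation under
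$\nu$. Let $h_n$ be the expected entropy, relative to $m$, of the conditional law of $x_{n+1}$ given
$x_1,\dots,x_n$. By the chain rule, $\sum_nh_n=H(\nu)$.

The function $\Gamma(y)=\sqrt{1+y^2}-1$ is comparable to $\min(|y|,y^2)$ and satisfies
\[
|\Gamma'|\le1,\qquad(\Gamma')^2\le2\Gamma,\qquad
\Gamma(y+z)\le\Gamma(y)+\Gamma'(y)z+2\min(z^2,|z|).
\]
Set $P_n=\E\int\Gamma(Y_n)\,dm$.

\smallskip\noindent{\it Step 1: bound on $P_n$.}
Let $g_n(y)=\int\Gamma'(Y_n(x))\widetilde W(x,y)\,m(dx)$. Then $|g_n|\le4$ and $\int g_n\,dm=0$.
Schur's test gives
\[
\int g_n^2\,dm\le16\int\Gamma'(Y_n)^2\,dm\le32\int\Gamma(Y_n)\,dm .
\]
Applying \eqref{gibbs} conditionally on $x_1,\dots,x_n$, we find
\[
\E\,g_n(x_{n+1})\le h_n+\E\int(e^{g_n}-1-g_n)\,dm\le h_n+CP_n .
\]
Now $Y_{n+1}=Y_n+z$ with $z=\widetilde W(\cdot,x_{n+1})/N$, and
$\int\min(z^2,|z|)\,dm\le CN^{-2}(N\omega(W)+\kappa^2)$. Therefore
\[
P_{n+1}\le\Bigl(1+\frac CN\Bigr)P_n+\frac{h_n}N+\frac C{N^2}\bigl(N\omega(W)+\kappa^2\bigr).
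\]
Since $P_0=0$, we obtain $NP_n\le C(H(\nu)+N\omega(W)+\kappa^2)$ for all $n$.

\smallskip\noindent{\it Step 2: conclusion.}
For $y\ge-2$ one has $e^{-\min(y,1)}-1+y\le C\,\Gamma(y)$. As $\int Y_n\,dm=0$, \eqref{gibbs} yields
\[
-\E\min\bigl(Y_n(x_{n+1}),1\bigr)\le h_n+CP_n .
\]
We sum over $n$ and use $y=\min(y,1)+(y-1)_+$ and $\widetilde W\ge W-2$. This gives
\[
\E\sum_i\Bigl(\frac1N\sum_{j<i}W(x_i,x_j)-3\Bigr)_+
\le\E F[W]+C\bigl(H(\nu)+N\omega(W)+\kappa^2\bigr).
\]
The same bound holds with $j>i$, by reversing the order of the particles. Adding the two proves
\eqref{keyineq}.
\end{proof}

Applying the lemma to $(1\pm W)/2$, we recover the estimate of Jabin and Wang \cite{JW} for bounded
symmetric kernels,
\begin{equation}\label{bounded}
\Bigl|\int F[W]\,d\nu\Bigr|\le C\,\|W\|_{L^\infty}\bigl(H(\nu)+1\bigr).
\end{equation}

\section{Control of terms for the joint law}

\subsection{Conventions}\label{conv}
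In Sections 5 and 6 we fix $N$, take $n$ large, and write $V$ and $\rho_N$ for $V^n$ and $\rho^n_N$.
We keep the functions $\br$ and $\psi$ of the singular problem. Once $\|V^n-V\|_{L^1}\le1/N$, we have
$\|e\|_{C^1}\le C/N$, and the quantity \eqref{rate} for $V^n$ is at most $3\eps_N$. All constants are
independent of $n$.

Let $0\le\chi\le1$ be a smooth even cutoff, equal to $1$ near the origin, and write
\[
V_0=\chi V,\qquad V_1=(1-\chi)V .
\]
We choose the support of $\chi$ so small that $2C_0\|\br\|_{L^\infty}\|V_0\|_{L^1}\le1$. Then
$\|V_1\|_{W^{1,\infty}}\le C$. By \eqref{h2},
\begin{equation}\label{Kbound}
|K^W_\varphi(x,y)|\le C\,V(x-y)
\min\Bigl(\|\nabla^2\varphi\|_\infty,\frac{\|\nabla\varphi\|_\infty}{|x-y|}\Bigr)
\qquad\text{for }W\in\{V_0,V\}.
\end{equation}

\subsection{Control from below and from above}

\begin{Lemma}\label{static}
Let $\Sigma_i=\frac1N\sum_{j\ne i}V(x_i-x_j)$. For a suitable constant $C_1$, the functional
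$\G(\nu)=E^{V_0}(\nu)+C_1N\eps_N$ satisfies
\begin{equation}\label{below}
H(\nu)+N\eps_N+\int\sum_i(\Sigma_i-C)_+\,d\nu\le C\,\G(\nu).
\end{equation}
For every symmetric kernel $K$ with $|K(x,y)|\le V(x-y)$,
\begin{equation}\label{above}
\Bigl|\int F[K]\,d\nu\Bigr|\le C\,\G(\nu).
\end{equation}
\end{Lemma}

\begin{proof}
Apply Lemma \ref{key} to $W=2C_0V_0$ and $m=\br$. It gives
$\int F[V_0]\,d\nu\ge-\frac12H(\nu)-CN\eps_N$. For $C_1$ large we thus have
$\G\ge\frac12H+N\eps_N$, and clearly $\int F[V_0]\,d\nu\le\G$. The middle term of \eqref{keyineq},
together with $V\le V_0+C$, completes the proof of \eqref{below}.

For \eqref{above}, the kernels $W_\pm=c\,(V_0+\|V_1\|_\infty\pm K)$ are nonnegative. For a small
constant $c$ they satisfy $\kappa\le1$ and $\omega(W_\pm)\le C\eps_N$. Lemma \ref{key} then gives
$\mp\int F[K]\,d\nu\le\int F[V_0]\,d\nu+C(H(\nu)+N\eps_N)\le C\,\G(\nu)$.
\end{proof}

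\begin{Proposition}\label{gron}
Smooth positive solutions of \eqref{drift} satisfy, for $t\le T$,
\[
\G(\nu(t))\le C\Bigl(\G(\nu(0))+\int_0^t\!\!\int|\beta|^2\,d\nu\,d\tau\Bigr).
\]
\end{Proposition}

\begin{proof}
Take $W=V_0$ in \eqref{ineq}. The last term is at most $C\G$ by \eqref{Kbound} and \eqref{above}.
Under $\br_N$, and given $x_i$, the vector $N\nabla_iF[V_1]$ is a sum of $N-1$ independent, centered
and bounded terms. Hoeffding's inequality gives $\int\exp(cN|\nabla_iF[V_1]|^2)\,d\br_N\le2$. Hence
$\int|b|^2\,d\nu\le C(H(\nu)+1)\le C\G$ by \eqref{gibbs}, and Gronwall's lemma applies.
\end{proof}

In particular, when $\rho_N(0)=\br(0)^{\otimes N}$,
\begin{equation}\label{Giid}
\G(\rho_N(t))\le CN\eps_N .
\end{equation}

\subsection{Conditioning on an event}
The bound \eqref{Giid} controls averages. To control tails, we apply Proposition \ref{gron} to a Doob
transform of the process.

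\begin{Lemma}\label{cond}
Let $p>1$ and $\rho_N(0)=\br(0)^{\otimes N}$. Let $t\le T$, and let $B\subset\Pi^{dN}$ have probability
$q>0$ under $\rho_N(t)$. Then, for symmetric $K$ with $|K|\le V$,
\begin{equation}\label{tails}
\log\frac1{\br_N(t,B)}\le Cq^{-1/p}N^{(2-p)_+},\qquad
\int_B|F[K]|\,d\rho_N(t)\le Cq^{1-1/p}N^{(2-p)_+}.
\end{equation}
\end{Lemma}

\begin{proof}
Let $g$ be smooth, with $0<g\le M$ and $\int g\,d\rho_N(t)=1$. Solve the backward equation
$\partial_\tau g_\tau+\Delta g_\tau-\nabla U\cdot\nabla g_\tau=0$ with $g_t=g$. Then $0<g_\tau\le M$,
and $\nu(\tau)=g_\tau\rho_N(\tau)$ is a probability density solving \eqref{drift} with
$\beta=2\nabla\log g_\tau$. Moreover
$\frac d{d\tau}\int g_\tau\log g_\tau\,d\rho_N=\frac14\int|\beta|^2\,d\nu$, so that
\[
H(\nu(0))+\frac14\int_0^t\!\!\int|\beta|^2\,d\nu\,d\tau=\int\log g\,d\nu(t)\le\log M .
\]

It remains to bound the energy of $\nu(0)$. Let $\ell=\min(p,2)$. Martingale differences satisfy
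$\|\sum d_j\|_p^\ell\le C\sum\|d_j\|_p^\ell$, by Burkholder's inequality. We apply this to the sum over
$j$ in \eqref{defF} and then to the sum over $i<j$. This gives
$\|F[V_0]\|_{L^p(\br_N)}\le CN^{2/\ell-1}\le CN^{(2-p)_+}$. Since
$\|g_0\|_{L^{p'}(\br_N)}\le M^{1/p}$, H\"older's inequality and Proposition \ref{gron} yield
\[
\G(g\rho_N(t))\le CM^{1/p}N^{(2-p)_+}.
\]
By bounded convergence, with $M=2/q$, the same holds for $g=\mathbf 1_B/q$.

A law supported in $B$ has relative entropy at least $\log(1/\br_N(B))$, so \eqref{below} gives the
first inequality. The second follows from \eqref{above}, applied to the two parts of $B$ on which
$F[K]$ has a constant sign.
\end{proof}

\section{Control of terms for the first marginal}

In this section $p>1$ and $\rho_N(0)=\br(0)^{\otimes N}$. Set $h=\rho_{N,1}-\br$ and
$\overline K_\varphi(x)=\int K_\varphi(x,y)\br(y)\,dy$. For smooth $\varphi$, \eqref{liouville} gives
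\[
\frac d{dt}\langle\rho_{N,1},\varphi\rangle
=\langle\rho_{N,1},\Delta\varphi\rangle-\frac{N-1}{2N}\langle\rho_{N,2},K_\varphi\rangle .
\]
We write
$\langle\rho_{N,2},K_\varphi\rangle=\langle\rho_{N,2},\widetilde K_\varphi\rangle
+2\langle h,\overline K_\varphi\rangle+\langle\br,\overline K_\varphi\rangle$
and subtract the equation for $\br$. This yields
\begin{equation}\label{eqh}
\frac d{dt}\langle h,\varphi\rangle
=\Bigl\langle h,\Delta\varphi-\frac{N-1}N\overline K_\varphi\Bigr\rangle
-\frac1N\int F[K_\varphi]\,d\rho_N-\langle\br,\nabla e\cdot\nabla\varphi\rangle .
\end{equation}
The source term is a commutator, so it has size $\eps_N$ rather than $\sqrt{\eps_N}$. The same structure
is used for Gaussian fluctuations, with smooth test functions, in \cite{WZZ,WZ}. The main difficulty
here is to reach test functions that are only bounded.

\begin{Proposition}\label{first}
For $t\le T$ we have $W_1(\rho_{N,1},\br)\le C\eps_N$ and $\|h\|_{L^1}\le C\eps_N\log N$. If $p>2$, then
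$\|h\|_{L^1}\le C/N$.
\end{Proposition}

\begin{proof}
For $m\in\{0,1\}$ let $D_m(t)=\sup\{\langle h(t),\varphi\rangle:\|\varphi\|_{C^m}\le1\}$. Fix such a
$\varphi$ and put $\varphi_\tau=e^{\tau\Delta}\varphi$. Then
$\|\varphi_\tau\|_{C^{m+j}}\le C\tau^{-j/2}$ for $\tau\le T+1$.

\smallskip\noindent{\it Step 1: the smallest scales.}
The flow \eqref{liouville} contracts $L^1$ and commutes with the simultaneous translation of all
particles. Hence
\[
\|\rho_{N,1}(t,\cdot+z)-\rho_{N,1}(t)\|_{L^1}\le N\|\br(0,\cdot+z)-\br(0)\|_{L^1}\le CN|z| .
\]
With $\tau_0=N^{-4}$ we deduce $\|h-e^{\tau_0\Delta}h\|_{L^1}\le C/N$.

\smallskip\noindent{\it Step 2: the linear term.}
Choose $0<\alpha<\min(1,d/p')$, so that $\int V|z|^{-\alpha}\,dz\le C$. We have
\[
\overline K_f(x)=\int\nabla V(z)\cdot\bigl(\nabla f(x)-\nabla f(x-z)\bigr)\br(x-z)\,dz .
\]
By \eqref{h2} and interpolation, differentiating under the integral if $m=1$,
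\begin{equation}\label{lin}
\|\overline K_f\|_{C^m}\le C\|f\|_{C^{m+1}}^\alpha\|f\|_{C^{m+2}}^{1-\alpha}.
\end{equation}
In particular $\|\overline K_{\varphi_\tau}\|_{C^m}\le C\tau^{-1+\alpha/2}$. We use \eqref{eqh} at time
$t'$ with the test function $\varphi_{t-t'+\tau_0}$, and recall that $h(0)=0$. This gives
\[
D_m(t)\le\frac CN+C\int_0^t\frac{D_m(t')\,dt'}{(t-t')^{1-\alpha/2}}
+\frac1N\int_{\tau_0}^{T+1}Q_m(\tau)\,d\tau,
\]
where $Q_m(\tau)$ is the supremum of $|\int F[K_{\varphi_\tau}]\,d\rho_N(t')|$ over $t'\le T$ and
$\|\varphi\|_{C^m}\le1$. The kernel in the second term is integrable. Multiplying by $e^{-\lambda t}$
with $\lambda$ large, we can absorb that term and obtain
\begin{equation}\label{Dm}
\sup_{t\le T}D_m(t)\le\frac CN\Bigl(1+\int_{\tau_0}^{T+1}Q_m(\tau)\,d\tau\Bigr).
\end{equation}

\smallskip\noindent{\it Step 3: the source term.}
By \eqref{Kbound}, \eqref{above} and \eqref{Giid},
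\[
Q_1(\tau)\le C\tau^{-1/2}N\eps_N,\qquad Q_0(\tau)\le C\tau^{-1}N\eps_N .
\]
With \eqref{Dm}, this proves the first two claims.

\smallskip\noindent{\it Step 4: removing the logarithm when $p>2$.}
Let $K$ be symmetric, with $|K|\le V$ and $\|K\|_{L^2(\br\otimes\br)}\le\delta^2$ for some
$\delta\le1/2$. The terms of $F[K]$ are orthogonal in $L^2(\br_N)$, so
$\|F[K]\|_{L^2(\br_N)}\le\delta^2$. The event $B=\{|F[K]|>\delta\}$ therefore has
$\br_N(B)\le\delta^2$. By the first inequality in \eqref{tails}, its probability $q$ under $\rho_N$
satisfies $q^{1/p}\le C/|\log\delta|$. The second inequality gives
\[
\int|F[K]|\,d\rho_N\le\delta+Cq^{1-1/p}\le C|\log\delta|^{1-p}.
\]
For $m=0$, \eqref{Kbound} shows that $\tau|K_{\varphi_\tau}|\le CV\min(1,\sqrt\tau/|x-y|)$. Since
$V\in L^p$ with $p>2$, the $L^2$ norm of the right-hand side is at most $C\tau^\gamma$ for some
$\gamma>0$. Consequently
\[
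Q_0(\tau)\le\frac C{\tau\,\log^{p-1}(2+1/\tau)} .
\]
This is integrable at $\tau=0$ because $p>2$, and \eqref{Dm} gives $D_0\le C/N$.
\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}

We first argue with the regularized potential of Section \ref{conv}. Applying \eqref{bounded} to $V_1$,
\[
\G(\rho_N(0))\le CN\bigl(\HN(0)+|\KN(0)|+\eps_N\bigr).
\]
Proposition \ref{gron} propagates this bound. A bounded initial density is allowed, because the solution
is smooth and positive for $t>0$ and $\G$ is continuous at $t=0$. By Lemma \ref{static} with $K=V$ we
have $N(\HN+|\KN|)\le C\G$. This is the estimate of Theorem \ref{T1}.

For Theorem \ref{T2} we double the number of particles. Let $2k\le N$ and $m=\br^{\otimes k}$, and
consider
\[
R=\rho_{N,2k}-\rho_{N,k}\otimes m-m\otimes\rho_{N,k}+m\otimes m .
\]
This is the second linear correlation of \cite{DJ1}, formed with blocks of $k$ particles. Group the
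particles into $M=\lfloor N/k\rfloor\ge2$ blocks. Their joint law has entropy at most $H(\rho_N)$
relative to $m^{\otimes M}$. For a symmetric kernel $W$ on $S^2$, with $S=\Pi^{dk}$, the functional
$F[W]$ of these $M$ blocks has expectation $\frac{M-1}2\int WR$. As $R$ is symmetric in the two blocks,
\eqref{bounded} gives
\[
\|R\|_{L^1}\le C\,\frac{H(\rho_N)+1}{M-1}\le Ck\,\eps_N .
\]
Let $\delta_k$ be the distance from $\rho_{N,k}$ to $\br^{\otimes k}$, either in $L^1$ or in $W_1$. From
\[
\rho_{N,2k}-m\otimes m=R+(\rho_{N,k}-m)\otimes m+m\otimes(\rho_{N,k}-m)
\]
we get $\delta_{2k}\le2\delta_k+Ck\eps_N$. Since $\delta_k$ is nondecreasing in $k$, iteration gives
\[
\delta_k\le2k\,\delta_1+Ck\log(2k)\,\eps_N\qquad\text{for }k\le N/2 .
\]
For $k>N/2$ this is trivial, because $\eps_N\ge1/N$. Proposition \ref{first} now yields
\eqref{m1}--\eqref{m3}.

It remains to let $n\to\infty$. The initial energy converges, since $\rho_N(0)$ is bounded. The entropy
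and the distances are lower semicontinuous under weak convergence. So is $\KN$: the $V^n$ are
nonnegative and converge locally uniformly off the origin, and the limit law has a density. The
opposite bound $\KN\ge-C(\HN+\eps_N)$ holds directly for the limit, by Lemma \ref{key} applied to a
small multiple of $V$. \qed

\section{Riesz potentials: proof of Theorem \ref{T3}}

Computations involving the dynamics are again made for $V^n$, with $n$ large depending on $N$. We
indicate where the limit is taken. Expectations are taken under $\rho_N$.

\subsection{The case $s\le d/2$}
Here $\br\equiv1$, and we may take $p=15/8$. For $k\in\mathbb Z^d\setminus\{0\}$ let
\[
e_k(x)=e^{2\pi\mathrm i k\cdot x},\qquad\lambda_k=4\pi^2|k|^2,\qquad
Z_k=N^{-1/2}\sum_je_k(X_j),\qquad S_k=\E|Z_k|^2 .
\]
Since $\overline K_{e_k}=\lambda_k\hat V(k)e_k$, It\^o's formula gives
\[
S_k'=2\lambda_k\Bigl(1-\bigl(1+\tfrac{N-1}N\hat V(k)\bigr)S_k\Bigr)
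-2N^{-1/2}\,\mathrm{Re}\,\E\bigl(\overline{Z_k}\,F[K_{e_k}]\bigr).
\]
We have $|Z_k|^2-1=2F[\mathrm{Re}\,e_k]$, so $S_k\le CN^{1/8}$ by \eqref{bounded} and \eqref{Giid}. As
$|Z_k|\le\sqrt N$, it follows that $\|Z_k\|_{L^3}\le CN^{5/24}$. The second inequality in
\eqref{tails}, applied to level sets, bounds $F[K_{e_k}]$ by $C\lambda_kN^{1/8}$ in weak $L^{15/8}$, and
hence in $L^{3/2}$. The last term above is therefore $O(\lambda_kN^{-1/6})$. Since $S_k(0)=1$, we find,
uniformly in $k$,
\begin{equation}\label{Sk}
S_k(t)-1=-\frac{\hat V(k)}{1+\hat V(k)}\Bigl(1-e^{-2\lambda_k(1+\hat V(k))t}\Bigr)+O(N^{-1/6}).
\end{equation}
This passes to the limit $n\to\infty$. As $S_k-1=(N-1)\int e_k(x-y)\,d\rho_{N,2}$, a single mode gives
$W_1(\rho_{N,2}(t),1)\ge c/N$.

For the entropy, take $W=e^{\tau\Delta}V\ge0$ with $\tau=N^{-1/(6d)}$. Then
\[
\sum_{k\ne0}\hat W(k)\le CN^{1/12},\qquad
\sum_{k\ne0}\hat W(k)\hat V(k)\ge cN\eps_N,\qquad\|W\|_{L^2}^2\le CN\eps_N .
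\]
By \eqref{Sk}, $\E F[W]=\frac12\sum_{k\ne0}\hat W(k)(S_k-1)\le-cN\eps_N$ for large $N$. Lemma
\ref{key} for $\lambda W$ gives $c\lambda N\eps_N\le C_0H(\rho_N)+C\lambda^2N\eps_N$. A small fixed
$\lambda$ proves (i).

\subsection{The case $s>d/2$: dissipation in the initial layer}
Near the origin, $V=b|x|^{-s}$ plus a smooth function, where $b=c_{d,s}a>0$. Set
\[
r=(b/N)^{1/s},\qquad\nn=N^2r^d\asymp N\eps_N,\qquad\Lambda=\int\br(0)^2 .
\]
Two particles at distance $r$ have an interaction energy of order one, and $\nn\to\infty$ is the order
of the number of such pairs. Independent data are out of equilibrium at this scale. The next lemma
quantifies the resulting dissipation.

\begin{Lemma}\label{drop}
There is $c_*=c_*(d,s)>0$ such that $\int_0^{r^2}\D(\rho_N)\,dt\ge c_*\Lambda\nn$ for large $N$.
\end{Lemma}

\begin{proof}
Suppose that $\int_0^{r^2}\D\,dt\le\eta^3\Lambda\nn$, where $\eta\le1/2$ will be chosen later. Below,
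$t\le r^2$, and $C_*$ denotes constants depending only on $d$ and $s$. Fix a nonzero smooth
$\theta\ge0$ supported in $[1,2]$, and let
\[
\phi(z)=\dv\bigl(z\,\theta(|z|)\bigr)+s\,\theta(|z|)|z|^{-s},\qquad c_1=\int_{\R^d}\phi>0 .
\]
Put $R=r\log N$. For $i\ne j$, let $\iota_{ij}$ be the indicator of the event that $|x_i-x_j|\le2r$ and
$|x_l-x_j|>R$ for all $l\notin\{i,j\}$. Define
\[
J=\sum_{i\ne j}\iota_{ij},\qquad\Psi=\sum_{i\ne j}\iota_{ij}\,\phi\Bigl(\frac{x_i-x_j}r\Bigr).
\]

\smallskip\noindent{\it Step 1: close pairs remain distributed as for independent particles.}
Consider the flows
\[
\dot X_i=-\nabla\psi(X_i)-v_i(X),\qquad\dot Y_i=-\nabla\psi(Y_i),
\]
started from the same random point of law $\br_N(0)$. By \eqref{drift}, $X$ has law $\rho_N(t)$, while
$Y$ has law $\br_N(t)$. Gronwall's lemma gives $\E\sum_i|X_i-Y_i|^2\le2r^2\eta^3\Lambda\nn$. The expected
number of indices with $|X_i-Y_i|>\eta r$ is thus at most $2\eta\Lambda\nn$. Move these particles back to
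$Y_i$, one at a time, and call the result $\hat X$.

Each move changes at most $C_*$ terms of $J$ and $\Psi$. Indeed, if the term $(i,j)$ changes, then
$\iota_{ij}=1$ before or after the move, and $x_j$ is then within $R$ of the old or the new position. A
point $x_j$ with $\iota_{ij}=1$ has exactly one other particle within distance $R$, so a ball of radius
$R$ contains at most $C_*$ such points.

Let $P$ be the number of pairs with $|Y_i-Y_j|\le3r$. Let $P'$ be the number of triples which satisfy in
addition $|Y_l-Y_j|\le2R$. Since $|\hat X_i-Y_i|\le\eta r$ for all $i$,
\[
J(\hat X)\le P,\qquad
\Bigl|\Psi(\hat X)-\sum_{i\ne j}\phi\Bigl(\frac{Y_i-Y_j}r\Bigr)\Bigr|\le C_*(\eta P+P').
\]
The $Y_i$ are independent. Hence $\E P\le C_*\Lambda\nn$ and $\E P'\le C\nn NR^d=o(\nn)$, and the sum in
the last display has expectation $(c_1+o(1))\Lambda\nn$. We conclude that
\begin{equation}\label{pairs}
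\E J\le C_*\Lambda\nn,\qquad\E\Psi\ge\bigl(c_1-C_*\eta-o(1)\bigr)\Lambda\nn .
\end{equation}

\smallskip\noindent{\it Step 2: such a distribution dissipates.}
Let $\xi_i=\sum_{j\ne i}\iota_{ij}\,(x_i-x_j)\,\theta(|x_i-x_j|/r)$. At most one $\iota_{ij}$ is nonzero
for each $i$. The isolation condition in $\iota_{ij}$ does not involve $x_i$, so $\xi_i$ is smooth in
$x_i$. Integration by parts gives
\[
\E\sum_i\xi_i\cdot\bigl(v_i+\nabla\psi(x_i)\bigr)=\E\sum_i\bigl(-\dv_i\xi_i+\xi_i\cdot\nabla_iU\bigr).
\]
On the right, the divergence and the force exerted by the partner $j$ add up to $-\Psi+O(J/N)$. All
other particles are at distance at least $R/2$ from $x_i$. By \eqref{h2}, their contribution is at most
\[
\frac{Cr}R\,\E\sum_{i\ne j}\iota_{ij}\Sigma_i
\le\frac C{\log N}\Bigl(\E J+\E\sum_i(\Sigma_i-C)_+\Bigr)=o(\nn),
\]
where we used \eqref{pairs}, \eqref{below} and \eqref{Giid}. On the left we use
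$\sum_i|\xi_i|^2\le4r^2J$ and $\sum_i|\xi_i|\le2rJ$. Altogether,
\[
\E\Psi\le2r\sqrt{\E J}\,\sqrt{\D}+o(\nn).
\]
Averaging over $t\in[0,r^2]$ and using \eqref{pairs}, we get $c_1-C_*\eta\le C_*\eta^{3/2}+o(1)$. This
is false for a small $\eta=\eta(d,s)$ and large $N$.
\end{proof}

\subsection{The case $s>d/2$: end of the proof}
Take $W=V$ in \eqref{ineq}. Since $E^V(\rho_N(0))=0$, Lemma \ref{drop} gives, for $t\ge r^2$,
\begin{equation}\label{EV}
E^V(\rho_N(t))\le-\frac{c_*}2\Lambda\nn+C-\int_0^t\E F[K_\psi]\,dt' .
\end{equation}
We also note, by scaling, that if $0\le W\le\lambda(b|x|^{-s}+C)$ with $\lambda\le C_0$, then
\begin{equation}\label{scal}
N\omega(W)\le C_*\|\br(t)\|_{L^\infty}\lambda^{d/s}\,\nn+C .
\end{equation}

\smallskip\noindent{\it Proof of (ii).}
The integral in \eqref{EV} is $O(t\nn)$, by \eqref{above} and \eqref{Giid}. As $H\ge0$, we get
$\E F[V]\le-c\,\nn$ for small $t>0$ and large $N$. This persists as $n\to\infty$, by lower
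semicontinuity. Lemma \ref{key} for $\lambda V$ and \eqref{scal} then give
\[
c\lambda\nn\le C_0H(\rho_N(t))+C\lambda^{d/s}\nn+C .
\]
Since $d/s>1$, a small fixed $\lambda$ proves the claim.

\smallskip\noindent{\it Proof of (iii).}
The idea is that the free energy lost at the start, when the density is concentrated, must be partly
recovered by time $T$. This can only happen through the first marginal. Let
$w(t)=W_1(\rho_{N,1}(t),\br(t))$. We use \eqref{eqh} with the time dependent test function $\psi$. By
\eqref{lin}, the function $\partial_t\psi+\Delta\psi-\frac{N-1}N\overline K_\psi$ is bounded in $C^1$.
Hence
\[
\Bigl|\int_0^T\E F[K_\psi]\,dt\Bigr|\le CN\Bigl(w(T)+\int_0^Tw\,dt\Bigr)+C .
\]
Inserting this in \eqref{EV} and letting $n\to\infty$, we obtain
\begin{equation}\label{up}
E^V(\rho_N(T))\le-\frac{c_*}2\Lambda\nn+CN\sup_{t\le T}w(t)+C .
\end{equation}

For the opposite bound, let $p_\tau$ be the periodic heat kernel. Up to an additive constant,
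$V=a'\int_0^\infty(p_\tau-1)\tau^{(d-s)/2-1}\,d\tau$ with $a'>0$. Set
\[
V_\flat=a'\int_0^\delta p_\tau\,\tau^{(d-s)/2-1}\,d\tau\ge0,
\]
where $\delta$ is so small that $2C_0\|V_\flat\|_{L^1}\le1$. The function $V-V_\flat$ is smooth, and its
Fourier coefficients at $k\ne0$ are nonnegative. Adding the diagonal terms to \eqref{defF} therefore
shows that $F[V-V_\flat]\ge-C$. Since $\br(T)\le2$, Lemma \ref{key} applies to $C_0V_\flat$. With
\eqref{scal} it gives
\[
E^V(\rho_N(T))\ge-C_*\nn-C .
\]
Take $\Lambda_0=2(C_*+1)/c_*$. Comparison with \eqref{up} yields $CN\sup_{t\le T}w(t)\ge\nn-C$, which
is (iii). \qed

\section{Conclusion}

At fixed viscosity, the mean field limit for repulsive potentials needs no information on $\hat V$, and
its rate is given by the single integral \eqref{rate}. For Riesz potentials this rate is optimal for the
entropy for all $0\le s<d$, for fixed marginals in $W_1$ when $s\ne d/2$, and for fixed marginals in
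$L^1$ when $s<d/2$.

Some logarithmic gaps remain. For $s>d/2$ our upper and lower bounds in $L^1$ differ by a factor
$\log N$. We expect that this factor can be removed from \eqref{m2}, but we have not proved it. At
$s=d/2$ our lower bound for the marginals is only $1/N$. The factor $\log(2k)$ in \eqref{m3} is absent
for regular forces \cite{La}. Finally, our constants degenerate as $\sigma\to0$, and Lemma \ref{key}
uses the lower bound on $V$. The vanishing viscosity and attractive cases of \cite{BJW1} are therefore
not addressed here.

\end{document}
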